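\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\bs}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\newcommand{\rad}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{On consecutive values of multiplicative functions\\ in short intervals and sparse progressions}
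\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ be a completely multiplicative function of modulus one. We prove that if the pairs $(u(n),u(n+1))$ miss a fixed open subset of the torus on a single interval or arithmetic progression of density $\exp(-(\log x)^c)$ in $[x,2x]$, then a bounded power of $u$ imitates a twisted Archimedean character up to $x$. This follows from a weighted form of the binary Elliott conjecture, valid on every such progression.
\end{abstract}

\section{Introduction}
According to Chowla's conjecture, consecutive values of the Liouville function behave like independent random signs. For a multiplicative $u:\N\to\bs^1$, the topological counterpart is that the subshift $X_u$ generated by $u$ should be all of $(\bs^1)^\N$, unless a power of $u$ resembles a character. Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} found that the resemblance can be temporary: their functions (the MRT functions) are aperiodic, yet follow one Archimedean character $n^{it}$ after another. To exclude this, put
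\[
D_q(f,g;x)^2:=\sum_{p\le x,\ p\nmid q}\frac{1-\re f(p)\overline{g(p)}}p,
\]
and call $f$ \emph{strongly aperiodic} if $\inf_{|t|\le x}D_1(f,\chi n^{it};x)\to\infty$ for each Dirichlet character $\chi$. Gomilko, Lema\'nczyk and de la Rue \cite{GLR} (see also \cite{FLR}) studied the Furstenberg systems of MRT functions. They asked, among other things, whether $X_u=(\bs^1)^\N$ whenever all powers of $u$ are aperiodic.

Blocks of length two are by now well understood on long intervals. Using Tao's theorem \cite{Tao} on logarithmic correlations, Klurman and Mangerel \cite{KM1,KM2} determined when the pairs $(u(n),u(n+1))$, $n\in\N$, are dense in the torus; see also \cite{Tardy}. Following work of Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pi}, Tao and Ter\"av\"ainen \cite{TT} bounded two-point correlations at almost all scales, in progressions whose modulus is a small power of $\log x$. The binary Elliott conjecture was then proved at all scales in \cite{OA1}, with a saving $(\log x)^{-c}$ for the Liouville function.

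Here we ask \emph{where} a given block occurs. A Furstenberg system does not see sets of density zero, and the estimates just quoted only reach densities $(\log x)^{-c}$. For general functions, bounds for long sums cannot do much better, because the values at the primes in $(x/2,x]$ already move a mean value by about $1/\log x$. We will consider much sparser sets
\begin{equation}\label{eq:S}
S=\{n:\ x<n\le x+y,\ n\equiv a \bmod q\},\qquad y\le x,\qquad \eta:=\frac y{qx}.
\end{equation}
Say that $f$ is \emph{$(C,q,x)$-pretentious} if $D_q(f,\chi n^{it};x)\le C$ for some $|t|\le x^2$ and some character $\chi$ modulo $sq^2$, where $s\le C$ is a positive integer. We show that this behaviour, which is that of the MRT functions, is the only reason for a block of length two to be missing from $S$.

\vspace{2ex}\noindent
{\bf Main Theorem.} {\em There is an absolute constant $c>0$ such that, for each integer $h\ne0$ and each $\vep>0$, the following holds with some $C=C(h,\vep)$. Let $x\ge C$ and let $S$ be as in \eqref{eq:S}, with
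\[
\eta\ge\exp(-(\log x)^c).
\]
Let $G_1,G_2$ be closed subgroups of $\bs^1$, and let $u_j:\N\to G_j$ be completely multiplicative. Then at least one of the following is true.
\begin{enumerate}
\item[(i)] For every $(\zeta_1,\zeta_2)\in G_1\times G_2$, at least $\eta^6|S|/C$ integers $n\in S$ satisfy
\[|u_1(n)-\zeta_1|<\vep\quad\text{and}\quad |u_2(n+h)-\zeta_2|<\vep.\]
\item[(ii)] There are $j\in\{1,2\}$ and $1\le k\le C$ such that $\zeta\mapsto\zeta^k$ is nontrivial on $G_j$ and $u_j^k$ is $(C,q,x)$-pretentious.
\end{enumerate}
If $(a(a+h),q)=1$, it is enough that $u_1,u_2$ be multiplicative.}
\vspace{2ex}

\begin{Cor}\label{c:main}
(a) Let $u:\N\to\bs^1$ be multiplicative, with all powers $u^k$, $k\ge1$, strongly aperiodic. For each $\vep>0$ and all large $x$, the pairs $(u(n),u(n+1))$ with $x<n\le x+x\exp(-(\log x)^c)$ are $\vep$-dense in $\bs^1\times\bs^1$.

(b) Fix $m\ge2$. If $q$ is large, then every residue class modulo $q$ contains an $n\le2\exp((\log q)^{1/c})$ for which $\Omega(n)$ and $\Omega(n+1)$ lie in any two prescribed classes modulo $m$.
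\end{Cor}

Part (b) uses the zero-free half-plane of \cite{OA3}; nothing else in the paper depends on it. We do not treat blocks of length three or more, so the question of \cite{GLR} is not answered here. Nor do we reach densities $x^{-c}$.

The Main Theorem is deduced in Section~\ref{s:weights} from a correlation estimate with a weight which favours integers having unusually many prime factors. That estimate is proved in Sections~\ref{s:graph} and~\ref{s:proof}. The corollary and some examples are in Section~\ref{s:last}.

Our argument belongs to the method of divisibility graphs \cite{HR,Pi}. From \cite{OA1} we take the use of padding divisors, the comparison with independent residues through Braverman's theorem, and the division of closed walks into those of large rank and those encoded by a forest. Edges whose endpoints share a long list of primes appear in \cite{OA2}. The main new point is that the weight, combined with a very large padding divisor, keeps the graph regular even though $S$ is very sparse. To use it, we prove the expansion estimate for arbitrary contractions in place of the padding, and we obtain the cancellation in the trace by symmetrization.

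\section{Weighted correlations}\label{s:weights}
The shift $h$ is fixed, and $o(1)$ refers to $x\to\infty$, uniformly in $S$, in the parameter $z$ below and in the functions involved. The letters $p,\ell$ denote primes, $\D$ is the closed unit disk, and $\omega_{\mathcal A}(n)$ counts the primes of $\mathcal A$ dividing $n$. Set
\[
T:=(\log x)^c,\qquad L:=\log T,\qquad \delta:=L^{-1/10},
\]
and let $\cH,\cP,\cQ$ be the sets of primes in
\[
(e^{T^3},e^{T^4}],\qquad (e^{T^{100}},e^{T^{101}}],\qquad (e^{T^{102}},e^{T^{102}/\delta}].
\]
Their reciprocal sums are $L+o(1)$, $L+o(1)$ and $\log(1/\delta)+o(1)$. Put $\cL:=\cH\cup\cQ$.

\subsection{Independent residues}
Let $\Gamma:=\prod_{\ell\in\cL\cup\cP}\Z/\ell\Z$, with its Haar measure. Integers are mapped to $\Gamma$ by reduction, and we speak of divisibility in $\Gamma$ in the obvious sense. A subset of $\Gamma$ is \emph{simple} if it is computed from conditions $\bn\equiv r\bmod\ell$ by an unbounded fan-in Boolean circuit of depth at most $D$ and size at most $e^{T^{300}}$. Here $D$ is an absolute constant, large enough for the finitely many constructions below. A \emph{simple function} is a linear combination of indicators of simple sets, with coefficients of total modulus at most $e^{T^{300}}$. The next lemma is a variant of the finite residue comparison of \cite{OA1}, and it fixes $c$.

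\begin{Lemma}\label{l:simple}
Let $c$ be small enough. Let $\phi$ be simple, and let $J$ be an arithmetic progression with at least $\sqrt x$ terms, whose difference is divisible by none of the primes that $\phi$ involves. Then the mean of $\phi$ on $J$ is $\E_\Gamma\phi+O(e^{-T^{300}})$.
\end{Lemma}

\begin{proof}
Put $U=T^{300}$. It suffices to treat a simple set with error $O(e^{-2U})$. If $r_\ell\in[0,\ell)$ is the residue modulo $\ell$, record the first $\lceil10U\rceil$ binary digits of $(r_\ell+\xi_\ell)/\ell$, where the $\xi_\ell$ are independent and uniform in $[0,1)$. Whatever the residues are, all of them are recovered from the digits by rounding, except with probability at most $e^{-3U}$. Our set thus becomes a circuit in the digits, of bounded depth and size $e^{O(U)}$.

Under Haar measure the digits are independent and unbiased. By Braverman's theorem \cite{Br}, any $t$-wise independent unbiased law, with a suitable $t=U^{O(1)}$, gives the circuit the same acceptance probability up to $e^{-3U}$. For a uniform element of $J$, any $t$ digits are within $e^{tU}/|J|$ of uniform. There are at most $e^{2U}$ digits, so by \cite[Theorem~2.1]{AGM} their joint law is within $O(e^{3tU}/|J|)$ of a $t$-wise independent unbiased one. This is $O(e^{-3U})$ when $c$ is small.
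\end{proof}

\subsection{The weight}
For $1\le z\le T$, define
\[
w(n,n'):=\begin{cases}z^{\omega_\cH(nn')}&\text{if }\omega_\cH(nn')\le3zL,\\0&\text{otherwise,}\end{cases}
\qquad Z:=\prod_{\ell\in\cH}\Bigl(1+\frac{2(z-1)}\ell\Bigr).
\]
Note that $w\le z^{3zL}\le e^{T^2}$. We will assume that
\begin{equation}\label{eq:eta}
\eta\ge\exp(-zL^2/2).
\end{equation}
Then $q\le1/\eta\le e^{T^2}$, so no prime of $\cL\cup\cP$ divides $qh$. Under the probability measure on $\Gamma$ with density $z^{\omega_\cH(\bn(\bn+h))}/Z$, the variable $\omega_\cH(\bn(\bn+h))$ is a sum of independent indicators, with mean $(2+o(1))zL$. Chebyshev's inequality and Lemma~\ref{l:simple} give
\begin{equation}\label{eq:meanw}
\sum_{n\in S}w(n,n+h)=(1+o(1))\,Zy/q.
\end{equation}

\begin{Th}\label{t:weighted}
For each $h\ne0$ and $\vep>0$ there is a $C$ with the following property. Let $x\ge C$ and $1\le z\le T$, and assume \eqref{eq:eta}. Let $f,g:\N\to\D$ be multiplicative, and suppose that $(a,q)=1$ or that $f$ is completely multiplicative. If
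\[
\Bigl|\sum_{n\in S}w(n,n+h)f(n)g(n+h)\Bigr|\ge\vep\sum_{n\in S}w(n,n+h),
\]
then $f$ is $(C,q,x)$-pretentious.
\end{Th}

\begin{proof}[Deduction of the Main Theorem]
Take $z=\max(1,2L^{-2}\log(1/\eta))$. Then $z\le T$, \eqref{eq:eta} holds, and $w\le\eta^{-6}$. Let $\nu$ be the law of $(u_1(n),u_2(n+h))$ when $n\in S$ has probability proportional to $w(n,n+h)$.

Suppose that (ii) fails with a large $C$. Consider a character $(\zeta,\zeta')\mapsto\zeta^{k_1}\zeta'^{k_2}$ which is nontrivial on $G_1\times G_2$, with $k_1,k_2$ bounded in terms of $\vep$. If it is nontrivial on $G_1$, then Theorem~\ref{t:weighted} makes its $\nu$-integral as small as we please. Otherwise we exchange the two functions and replace $(a,h)$ by $(a+h,-h)$; this changes $S+h$ by $O(1)$ elements only.

Let $0\le\phi\le1$ be the tent function supported on the $\vep$-neighbourhood of $(\zeta_1,\zeta_2)$. Its Haar integral over $G_1\times G_2$ is $\gg\vep^2$. Approximating $\phi$ uniformly by a trigonometric polynomial, we get $\int\phi\,d\nu\gg\vep^2$. Now (i) follows from \eqref{eq:meanw} and $w\le\eta^{-6}$.
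\end{proof}

\section{Expansion of divisibility graphs}\label{s:graph}
Let $\cD$ be the set of squarefree products of at most $T^8$ primes of $\cL$. Then $|hpd|\le e^{T^{111}}$ for $p\in\cP$ and $d\in\cD$. Let $e^{T^{112}}\le W\le2e^{T^{112}}$ be an integer and put $V=\{1,\dots,W\}$. A family $(B_p)_{p\in\cP}$ of $V\times V$ matrices depending on $\bn\in\Gamma$ is \emph{admissible} if, for all $\bn$:
\begin{enumerate}
\item[(A1)] $B_p$ depends only on the coordinates of $\bn$ in $\cL$. Each entry is a combination, with coefficients of total modulus at most $e^{T^{120}}$, of circuits of depth at most $D-2$ and size at most $e^{T^{120}}$.
\item[(A2)] $B_p(u,v)=0$ unless $v=u+hpd$ with $d\in\cD$ and $d\mid\bn+u$.
\item[(A3)] The matrix $|B_p|:=(|B_p(u,v)|)_{u,v}$ has operator norm at most $1$.
\end{enumerate}

\begin{Prop}\label{p:expansion}
For an admissible family there is a function $\mathcal E\ge0$ on $\Gamma$ such that, for all $\bn\in\Gamma$ and all $F_1,F_2:V\to\D$,
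\begin{multline*}
\sum_{p\in\cP}\sum_{u,v\in V}\Bigl(\one_{p\mid\bn+u}-\frac1p\Bigr)B_p(u,v)F_1(u)F_2(v)\\
\ll L^{-1/2}\sum_{u\in V}\bigl(|F_1(u)|^2+|F_2(u)|^2\bigr)\bigl(L+\omega_\cP(\bn+u)\bigr)+\mathcal E(\bn).
\end{multline*}
The mean of $\mathcal E$ is $O(We^{-T^{99}})$ on every progression with at least $\sqrt x$ terms whose difference has no prime factor in $\cL\cup\cP$.
\end{Prop}

We use the parameters $k=\lceil T^{113}\rceil$, $K=\lfloor T^{30}\rfloor$ and $r=\lceil T^{25}\rceil$.

\subsection{Symmetrization}
Write $\bn^0=\bn$, and let $\bn^1$ be an independent Haar element of $\Gamma$. A \emph{walk} of length $j$ from $u_0\in\Z$ consists of primes $p_i\in\cP$, numbers $t_i=\pm hd_i$ with $d_i\in\cD$, and types $\sigma_i\in\{0,1\}$, for $1\le i\le j$. Its vertices are $u_i=u_{i-1}+t_ip_i$. The walk is \emph{open} if
\[
d_i\mid\bn+u_i\quad\text{and}\quad p_i\mid\bn^{\sigma_i}+u_i\qquad(1\le i\le j).
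\]
Its Haar probability of being open is at most $[d_1,\dots,d_j]^{-1}\prod1/p$, with one factor for each distinct pair $(p,\sigma)$ that occurs. For $j\le2k$ we have
\begin{equation}\label{eq:lcm}
\sum_{d_1,\dots,d_j\in\cD}\frac1{[d_1,\dots,d_j]}\le(1+jT^8+2L)^{jT^8}\le e^{jT^9}.
\end{equation}
Indeed, list the primes of each $d_i$ in $\lfloor T^8\rfloor$ places. Each place is blank, repeats an earlier place, or holds a new prime $\ell$ and contributes $1/\ell$.

Call $u$ \emph{bad} if some open walk from $u$, of length $3\le j\le K$, has $p_1,\dots,p_{j-1}$ distinct and $p_j=p_1$.

\begin{Lemma}\label{l:bad}
A given $u$ is bad with Haar probability at most $e^{-T^{100}/2}$.
\end{Lemma}

\begin{proof}
If $\sigma_1\ne\sigma_j$, we gain an extra factor $1/p_1$. If $\sigma_1=\sigma_j$, the walk can be open only when $p_1\mid\sum_{1<i<j}t_ip_i$. Since $p_1\nmid t_2$, the other data then confine $p_2$ to one class modulo $p_1$, on which $\sum1/p_2\le3T^{101}e^{-T^{100}}$. By \eqref{eq:lcm}, the probability is at most $\sum_{j\le K}(8Le^{T^9})^j\cdot3T^{101}e^{-T^{100}}$.
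\end{proof}

We work on $\mathbb C^V\oplus\mathbb C^V$. Let $\Pi$ be the projection onto the vertices which are not bad. Let $\Delta_p$ be multiplication by $\one_{p\mid\bn^0+u}-\one_{p\mid\bn^1+u}$, and put
\[
\tilde B_p:=\begin{pmatrix}0&B_p\\B_p^*&0\end{pmatrix},\qquad X_p:=\Pi\Delta_p\tilde B_p\Pi.
\]
By (A2), $\Delta_p$ commutes with $\tilde B_p$, so $X_p$ is a Hermitian contraction. Define the non-backtracking operator $\cM$ on families of vectors $(v_p)_{p\in\cP}$ by
\[
(\cM v)_p:=\sum_{p'\ne p}X_{p'}v_{p'}.
\]
The following is a form of the Ihara--Bass argument (cf.\ \cite{BC,Pi,OA1}).

\begin{Lemma}\label{l:bass}
If $\lambda\ge2$ exceeds the spectral radius of $\cM$, then for every $v$
\[
\Bigl|\sum_p\langle v,X_pv\rangle\Bigr|\le\lambda\|v\|^2+\frac2\lambda\sum_p\|X_pv\|^2.
\]
\end{Lemma}

\begin{proof}
For real $|s|\le1/\lambda$, consider the Hermitian matrix
\[Y(s)=I-\sum_psX_p(I+sX_p)^{-1}.\]
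Suppose that $Y(s)v=0$ with $v\ne0$, and put $v_p=(I+sX_p)^{-1}v$. Then $v=s\sum_pX_pv_p$, whence $v_p=v-sX_pv_p=s\sum_{p'\ne p}X_{p'}v_{p'}$. So $1/s$ is an eigenvalue of $\cM$, which is impossible. As $Y(0)=I$, every $Y(s)$ is positive definite. Finally, $Y(s)\le I-s\sum X_p+2s^2\sum X_p^2$; take $s=\pm1/\lambda$.
\end{proof}

\subsection{Closed walks}
\begin{Lemma}\label{l:trace}
If $\bn^0,\bn^1$ are independent Haar elements, then $\E\|\cM^k\|_{\rm HS}^2\le(C_1L)^k$, with $C_1$ absolute.
\end{Lemma}

\begin{proof}
The expectation is at most
\[
|\cP|\sum\bigl|\E\tr(X_{p_1}\cdots X_{p_{2k}})\bigr|,
\]
where the sum runs over the sequences with $p_i\ne p_{i+1}$ for $i<2k$, $i\ne k$. Exchanging the $p$-coordinates of $\bn^0$ and $\bn^1$ changes the sign of $X_p$ and leaves every other $X_{p'}$ unchanged. So we may assume that each prime occurs an even number of times. In particular, there are at most $k$ distinct primes.

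Expand the trace and take absolute values. We obtain a sum over closed open walks in the two copies of $V$ which avoid the bad vertices, each with weight $\prod_i|\tilde B_{p_i}(u_{i-1},u_i)|\le1$. In either half of such a walk, no prime is repeated within $K$ consecutive steps, as a shortest repetition would start at a bad vertex. Thus each prime occurs at most $3k/K$ times.

The \emph{shape} of a walk consists of the $t_i$, the $\sigma_i$, and the partition $\mathcal C$ of $\{1,\dots,2k\}$ according to equality of the primes. Write $\gamma(i)$ for the class of $i$, and put
\[
v_i:=\sum_{j\le i}t_je_{\gamma(j)}\in\mathbb Q^{\mathcal C}.
\]
A class is \emph{mixed} if it contains steps of both types. If $\gamma$ is not mixed and $i,j\in\gamma$, then an open walk with primes $\mathbf p=(p_\gamma)$ satisfies
\begin{equation}\label{eq:constraint}
p_\gamma\mid(v_i-v_j)\cdot\mathbf p.
\end{equation}
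Call the shape \emph{wild} if it has at least $r$ mixed classes, or if there are $r$ such triples $(\gamma,i,j)$ for which the $2r$ vectors $e_\gamma$, $v_i-v_j$ are linearly independent. Otherwise call it \emph{tame}.

\smallskip
\emph{Wild shapes.} Put $b=e^{-T^{100}}$. If there are $r$ mixed classes, we gain a factor $b^r$ over $\prod_\gamma1/p_\gamma$. In the other case, let the $p_\gamma\in\cP$ be independent, with law proportional to $1/p$; this law has atoms at most $b$. We claim that the $r$ conditions \eqref{eq:constraint} hold with probability at most $b^{r/4}$.

Let $\mathbf y$ consist of the coordinates of $\mathbf p$ other than the $r$ moduli $p^{(1)},\dots,p^{(r)}$. The restrictions $a_1,\dots,a_r$ of the vectors $v_i-v_j$ to these coordinates are linearly independent. By the Cauchy--Schwarz inequality, the square of our probability is at most the probability that $p^{(m)}\mid a_m\cdot(\mathbf y-\mathbf y')$ for all $m\le r$, where $\mathbf y'$ is an independent copy of $\mathbf y$. Any $j$ given forms $a_m\cdot(\mathbf y-\mathbf y')$ vanish together with probability at most $b^j$. A nonzero value has modulus at most $W$, hence at most $k$ prime factors, so $p^{(m)}$ divides it with conditional probability at most $kb$. The total is at most $(b+kb)^r\le b^{r/2}$, as claimed.

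By \eqref{eq:lcm}, the wild shapes contribute at most
\[
2W(2k)^{2k}4^{2k}e^{2kT^9}(2L)^kb^{r/4}\le\exp\bigl(O(T^{122})-T^{125}/4\bigr)\le1.
\]

\emph{Tame shapes.} We first show that only $e^{O(k)}$ partitions occur in tame shapes. Take a maximal family of triples with independent vectors as above. Let $E$ be the span of these vectors, so that $\dim E<2r$. Choose a basis of $\mathbb Q^{\mathcal C}/E$ among the images of the $e_\gamma$. Call $\gamma$ \emph{ordinary} if it is not mixed and $e_\gamma$ belongs to this basis. Fewer than $3r$ classes are not ordinary, and they contain at most $9rk/K\le k/T^4$ steps.

By maximality, $v_i-v_j\in\mathbb Qe_\gamma+E$ whenever $i,j$ lie in an ordinary class $\gamma$. So the images $\bar v_{i-1},\bar v_i$ modulo $E$, for $i\in\gamma$, all lie on one line of direction $e_\gamma$. Join each ordinary $\gamma$ to these points. The resulting bipartite graph is a forest, because a cycle would give a nontrivial relation between basis vectors. It has at most $3k+1$ vertices, so there are $e^{O(k)}$ possibilities for it up to isomorphism.

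Delete the non-ordinary steps and cut the walk in the middle. Each remaining segment gives a path $\bar v_{i-1},\gamma(i),\bar v_i,\gamma(i+1),\dots$ in the forest. This path does not backtrack, since $\bar v_{i-1}\ne\bar v_i$ and $\gamma(i)\ne\gamma(i+1)$. It is therefore determined by its endpoints. The endpoints of all segments, the non-ordinary steps and their partition can be chosen in $k^{O(k/T^4)}\le2^k$ ways. Together with the forest, these data determine $\mathcal C$.

Now fix one of these partitions, the types, the primes, and the $\cL$-coordinates of $\bn$. Each walk is open with conditional probability at most $\prod_\gamma1/p_\gamma$. The weights of all the closed walks add up to $\tr(|\tilde B_{p_1}|\cdots|\tilde B_{p_{2k}}|)\le2W$, by (A3). So the tame shapes contribute at most $e^{O(k)}(2L)^kW$. Since $W|\cP|\le e^k$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:expansion}]
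Let $\bn$ be uniform on the progression. For fixed $\bn^1$, both $\|\cM^k\|_{\rm HS}^2$ and the event that $u$ is bad are simple. Indeed, the latter is a union of at most $e^{T^{142}}$ conjunctions, and the expansion of the former has coefficients of total modulus at most $e^{T^{234}}$. So Lemmas~\ref{l:bad} and~\ref{l:trace} remain true up to a constant factor. In particular, the spectral radius of $\cM$ is less than $\lambda=2\sqrt{C_1L}$, except with probability $O(4^{-k})$. Likewise, $m(u):=\omega_\cP(\bn^0+u)+\omega_\cP(\bn^1+u)$ has second moment $O(L^2)$.

Let $v=(\zeta\overline{F_1},F_2)$ with $|\zeta|=1$. For a suitable $\zeta$, twice the modulus of our sum equals $\E_{\bn^1}\sum_p\langle v,\Delta_p\tilde B_pv\rangle$. Replacing $\Delta_p\tilde B_p$ by $X_p$ changes the inner sum by at most
\[
2\sum_p\|\Delta_p(I-\Pi)v\|\,\|\Delta_pv\|\ll\Bigl(\sum_{u\text{ bad}}m(u)\Bigr)^{1/2}\Bigl(\sum_{u}m(u)\Bigr)^{1/2}.
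\]
The right-hand side has mean $O(WLe^{-T^{100}/8})$. If the spectral radius is less than $\lambda$, we apply Lemma~\ref{l:bass} and $\|X_pv\|\le\|\Delta_pv\|$. Otherwise we use the trivial bound $2W|\cP|$. Averaging over $\bn^1$, and collecting the two errors in $\mathcal E$, gives the result.
\end{proof}

\section{Proof of Theorem~\ref{t:weighted}}\label{s:proof}
For $p\in\cP$, let
\[
S_p:=\{n:\ px<n\le p(x+y),\ n\equiv pa\bmod q\},\qquad n^+:=n+ph.
\]
The multiples of $p$ in $S_p$ form the set $pS$. We will compare
\[
A^0_p:=\frac q{yZ}\sum_{n\in pS}w(n,n^+)f(n)g(n^+)\quad\text{with}\quad A_p:=\frac q{pyZ}\sum_{n\in S_p}w(n,n^+)f(n)g(n^+).
\]
The first is essentially $f(p)g(p)$ times our correlation. The sets $pS$ hardly overlap, so the pairs $(n,n^+)$ do not form an expander. In Section~\ref{s:pad} we multiply both entries by a random $d\in\cD$. The resulting vertices have so many factorizations that, for every $p$, their law is essentially dominated by one and the same measure. Proposition~\ref{p:expansion} then shows that $A_p^0\approx A_p$ on average. In Section~\ref{s:avg} we show that $A_p$ is small on average unless $f$ is pretentious.

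\subsection{Padding}\label{s:pad}
\begin{Prop}\label{p:decouple}
For any $c_p\in\D$, we have $\sum_{p\in\cP}\frac{c_p}p(A^0_p-A_p)=o(L)$.
\end{Prop}

Put $\kappa=T^7$ and $\Lambda=T^{102}/\delta^2$. Let $z_\ell=z$ for $\ell\in\cH$ and $z_\ell=1$ for $\ell\in\cQ$, and set
\[
Z_0=\prod_{\ell\in\cL}\Bigl(1+\frac{z_\ell-1}\ell\Bigr),\quad Z_1=\prod_{\ell\in\cL}\Bigl(1+\frac\kappa\ell\Bigr),\quad Z_2=\prod_{\ell\in\cL}\Bigl(1+\frac{\kappa+z_\ell-1}\ell\Bigr).
\]
Since $\sum_{\cL}\kappa^2/\ell^2=o(1)$, we have $Z\sim Z_0^2$ and $Z_2\sim Z_0Z_1$. Let $\pi(d)=\kappa^{\omega_\cL(d)}/(dZ_1)$. This is the law of a squarefree $d$ which contains each $\ell\in\cL$ independently with probability $\kappa/(\ell+\kappa)$. Write $\rad N$ for the product of the primes of $\cL$ dividing $N$.

Given $p\in\cP$, $d\in\cD$ and $n\in S_p$, put
\[
N=dn,\qquad N^+=dn^+,\qquad \alpha=\rad N/d,\qquad\beta=\rad{N^+}/d.
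\]
We call $(d,n)$ a \emph{$p$-edge} from $N$ to $N^+$ if $d\alpha,d\beta\in\cD$ and
\begin{equation}\label{eq:regular}
\begin{gathered}
\omega_\cH(\alpha),\,\omega_\cH(\beta)\ge zL/2,\qquad\omega_\cH(\alpha\beta)\le3zL,\\
\omega_\cQ(\alpha),\,\omega_\cQ(\beta)\ge15,\qquad\alpha,\beta\le e^\Lambda.
\end{gathered}
\end{equation}
Its \emph{mass} and its \emph{value} are
\[
\mu:=\frac q{yZ}\,\pi(d)z^{\omega_\cH(\alpha\beta)}\quad\text{and}\quad f(\alpha)g(\beta)f\Bigl(\frac N{\rad N}\Bigr)g\Bigl(\frac{N^+}{\rad{N^+}}\Bigr).
\]
A set of $p$-edges is \emph{negligible} if the sum of $(\one_{p\mid N}+1/p)\mu$ over it is $o(1)$, uniformly in $p$.

Sums over $n\in pS$ or $n\in S_p$ will be computed, by Lemma~\ref{l:simple}, in the following \emph{model}. The number $d$ has law $\pi$. The residues of $n$ modulo the primes $\ell\in\cL$ are independent of $d$ and of each other. The classes $0$ and $-ph$ have probability $z_\ell/(\ell+2z_\ell-2)$, and every other class has probability $1/(\ell+2z_\ell-2)$.

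\begin{Lemma}\label{l:values}
The sum of mass times value over the $p$-edges with $p\mid N$ is $A_p^0+o(1)$. Over all $p$-edges it is $p(A_p+o(1))$.
\end{Lemma}

\begin{proof}
Let $n$ be uniform in $pS$ or in $S_p$, and let $d$ have law $\pi$. The probability that $\ell^2\mid N$ or $\ell^2\mid N^+$ for some $\ell\in\cL$ is $O(\kappa e^{-T^3})$. The weights are at most $e^{T^2}$, so these cases are negligible. In all other cases $\alpha=\rad n$, $\beta=\rad{n^+}$, and an edge has mass $\pi(d)w(n,n^+)q/(yZ)$ and value $f(n)g(n^+)$.

It remains to see that $(d,n)$ is an edge with probability $1-o(1)$ in the model. For the conditions on $\omega_\cH$ and $\omega_\cQ$ this is Chebyshev's inequality. For the others it is Markov's inequality, since $\log\alpha$ and $\log\beta$ have mean $O(\delta\Lambda)$, and $\omega_\cL(d\alpha\beta)$ has mean $O(\kappa L)$.
\end{proof}

Let $N^*$ be the largest power of $2$ not exceeding $N$, put $q_N=q/(N,q)$, and define
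\[
\rho(N):=\frac1{\Lambda Z_2N^*}\cdot\frac q{\varphi(q_N)}\prod_{\ell\mid\rad N}(\kappa+z_\ell).
\]
Let $\mathcal N$ be the set of all endpoints of edges, for all $p$.

\begin{Lemma}\label{l:mass}
We have $\sum_{N\in\mathcal N}\rho(N)(L+\omega_\cP(N))\ll L$.
\end{Lemma}

\begin{proof}
For $N\in\mathcal N$, write $N=bm$ with $b=\rad N$. Then $xe^{-\Lambda}\le m\le xe^\Lambda$, and $m$ has no prime factor in $\cL$ other than those of $b$. Moreover, $q_N$ takes at most two values, and each of them leaves $\varphi(q_N)$ classes for $m$ modulo $q$. Apply Lemma~\ref{l:simple} to each class in each dyadic range of $m$. The sum is
\[
\ll\frac L{Z_2}\sum_b\ \prod_{\ell\mid b}\frac{\kappa+z_\ell}\ell\prod_{\ell\in\cL,\ \ell\nmid b}\Bigl(1-\frac1\ell\Bigr)\le L.\qedhere
\]
\end{proof}

Let $\deg_p(N)$ be the total mass of the $p$-edges starting at $N$, divided by $p\rho(N)$. Define $\deg^+_p(N)$ in the same way for the edges ending at $N$. The next lemma is where the weight and \eqref{eq:eta} are needed.

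\begin{Lemma}\label{l:degree}
The $p$-edges with $\deg_p(N)>\delta^{-3}$ or $\deg_p^+(N^+)>\delta^{-3}$ form a negligible set.
\end{Lemma}

\begin{proof}
We treat $\deg_p$; for $\deg_p^+$, exchange $n$ and $n^+$. As before, we may assume that $d$ is coprime to $nn^+$, so that $\alpha=\rad n$ and $\beta=\rad{n^+}$.

Any $p$-edge starting at $N$ has the form $(d_1,n_1)=(d\alpha/\alpha_1,\,n\alpha_1/\alpha)$ with $\alpha_1\mid d\alpha$. Since $n,n_1\in S_p$, and by \eqref{eq:regular},
\begin{equation}\label{eq:close}
\alpha_1\equiv\alpha\bmod q_N,\qquad|\log(\alpha_1/\alpha)|\le2y/x,\qquad\omega_\cH(\alpha_1)\le3zL.
\end{equation}
The primes of the corresponding $\beta_1$ divide $n\alpha_1+ph\alpha$ and do not divide $\alpha\alpha_1$. Let $j$ be the number of primes of $\cH$ with these two properties, and put $Y(\alpha_1)=z^{\min(j,3zL)}$. Using $1/d_1\ll px/N$ and $Z_2/(Z_1Z)\sim1/Z_0$, we obtain
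\begin{equation}\label{eq:Phi}
\deg_p(N)\ll\Phi:=\frac{x\varphi(q_N)\Lambda}{yZ_0}\sum_{\alpha_1}\theta(\alpha_1)Y(\alpha_1).
\end{equation}
Here the sum is over the $\alpha_1\mid d\alpha$ satisfying \eqref{eq:close}, and $\theta$ is the law of a divisor of $d\alpha$ which contains each prime independently with probability $z_\ell/(\kappa+z_\ell)$. The number $q_N=q/(a,q)$ is constant. For fixed $d$, the function $w\Phi$ restricted to our edges is simple. By Markov's inequality, it suffices to show that in the model the integral of $\Phi$ over these edges is $O(\delta^{-2})$.

For $\alpha_1=\alpha$, \eqref{eq:regular} gives
\[
\theta(\alpha)Y(\alpha)\le\kappa^{-15-zL/2}z^{3zL}\le T^{-105}e^{-zL^2/2}\le\eta/\Lambda.
\]
So this term contributes at most $1$ to $\Phi$.

Let $\alpha_1\ne\alpha$, and condition on $d$ and $\alpha$. For $\ell\in\cH$ not dividing $\alpha\alpha_1$, the event $\ell\mid n\alpha_1+ph\alpha$ has probability at most $1/(\ell-1)$, unless $\ell\mid\alpha_1-\alpha$. In that case it has probability at most $z/(\ell-1)$, and there are at most $T^{111}$ such $\ell$. Hence $Y(\alpha_1)$ has conditional mean $O(Z_0)$.

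It remains to show that, given $\alpha$, with $d$ distributed by $\pi$ and $\alpha_1$ by $\theta$,
\begin{equation}\label{eq:prob}
\mathbb P\bigl((d,\alpha)=1,\ \alpha_1\ne\alpha,\text{ and \eqref{eq:close} holds}\bigr)\ll\frac y{x\varphi(q_N)T^{102}}.
\end{equation}
Write $\alpha_1=\alpha'b$ with $\alpha'\mid\alpha$ and $(b,\alpha)=1$. Then $\alpha'$ and $b$ are independent, and $b$ contains each $\ell\nmid\alpha$ independently with probability at most $z_\ell/\ell$. If $b=1$, then \eqref{eq:close} forces $\alpha_1=\alpha$. So let $b=b'\ell$, and note that $\mathbb P(b=b'\ell)\le\mathbb P(b=b')\cdot2z_\ell/\ell$.

Given $\alpha'$ and $b'$, \eqref{eq:close} confines $\ell$ to one class modulo $q_N$ and to an interval of logarithmic length $4y/x$. Recall that $qx/y\le e^{T^2}$. By the Brun--Titchmarsh inequality, the sum of $z_\ell/\ell$ over these $\ell$ is
\[
\ll\frac y{x\varphi(q_N)T^{102}}\quad\text{for }\ell\in\cQ,\qquad\ll\frac{zy}{x\varphi(q_N)T^3}\quad\text{for }\ell\in\cH.
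\]
The first bound settles the case where $b$ has a prime factor in $\cQ$. If it has none, then $b\le e^{T^6}$, and \eqref{eq:close} forces $\alpha'$ to contain every prime of $\cQ$ dividing $\alpha$. This has probability at most $\kappa^{-15}=T^{-105}$, and the second bound completes the proof of \eqref{eq:prob}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:decouple}]
Take $W$ equal to $q$ times a power of $2$, and cut the integers into windows $jW+V$. All endpoints lie in $[x,xe^{T^{112}}]$. Mark the powers of $2$ in this range, its two ends, and all the points $dpx$ and $dp(x+y)$. Discard the windows within $2W$ of a marked point. The remaining ones form runs of consecutive windows; discard also the runs with fewer than $\sqrt x$ windows.

We have discarded at most $x^{2/3}$ integers of the range, and the $p$-edges at one integer have mass $x^{-1+o(1)}$. For given $p$ and $d$, only $O(p^2dy/W)$ edges join different windows. So the $p$-edges which do not lie inside a retained window are negligible.

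Fix a run. Throughout it, $N^*$ is constant, and so is the truth of each condition $dpx<N\le dp(x+y)$. The class of $N=jW+u$ modulo $q$ depends only on $u$. Therefore the edges, their masses, $\rho$ and the degrees are given by fixed formulas in the $\cL$-coordinates of $\bn=jW$. We use these formulas for every $\bn\in\Gamma$.

In particular, $\deg_p(N)=\sum_{i\le m}b_i\one_{E_i}$ with $b_i\ge0$ and $m\le e^{T^{112}}$. Here the $E_i$ are the conjunctions $\{\rad N=d\alpha,\ \rad{N+hpd}=d\beta\}$. Take $\min(\lceil m\delta^3b_i\rceil,4m)$ copies of each $E_i$. At most $2m$ of the copies hold if $\deg_p(N)\le\delta^{-3}$, and at least $4m$ hold if $\deg_p(N)\ge4\delta^{-3}$. Circuits of bounded depth and polynomial size can count approximately, to within any fixed factor greater than $1$ \cite{Aj}. So there is such a circuit $\psi_p(N)\in\{0,1\}$ which equals $1$ in the first case and $0$ in the second. Define $\psi^+_p$ from $\deg_p^+$ in the same way.

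For a $p$-edge from $N=\bn+u$ to $N^+=\bn+v$, with $u,v\in V$, put
\[
B_p(u,v):=\frac{\delta^3}4\,c_pf(\alpha)g(\beta)\,\psi_p(N)\psi^+_p(N^+)\,\frac{\mu}{p\sqrt{\rho(N)\rho(N^+)}},
\]
and let the other entries vanish. Schur's test with the function $\sqrt\rho$ gives (A3). Conditions (A1) and (A2) hold by construction. On each window of the run, apply Proposition~\ref{p:expansion}, after scaling, to
\[
F_1=\one_{\mathcal N}(N)\sqrt{\rho(N)}\,f(N/\rad N),\qquad F_2=\one_{\mathcal N}(N)\sqrt{\rho(N)}\,g(N/\rad N).
\]
Now sum over all windows of all runs. On $\mathcal N$ we have $\rho(N)\le e^{T^9}/N^*$, so the terms $\mathcal E$ contribute $O(T^{112}e^{T^9-T^{99}})$. The other terms on the right contribute $O(\sqrt L)$, by Lemma~\ref{l:mass}. By Lemmas~\ref{l:values} and~\ref{l:degree}, the left-hand sides add up to
\[
\frac{\delta^3}4\sum_{p\in\cP}\frac{c_p}p\bigl(A_p^0-A_p+o(1)\bigr).
\]
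Since $\delta^{-3}\sqrt L=L^{4/5}$, the proposition follows.
\end{proof}

\subsection{Correlations averaged over the shift}\label{s:avg}
We need the Matom\"aki--Radziwi\l\l\ theorem in progressions, in the following form.

\begin{Th}[\cite{KMT,BGS}]\label{t:KMT}
For each $\vep>0$ there is a $C$ such that the following holds. Let $Q\le\exp(\sqrt{\log X})$, $H\ge\max(Q,C)$ and $HQ\le\sqrt X$. If $f:\N\to\D$ is multiplicative and
\[
\sum_{\substack{X<m\le2X\\(m,Q)=1}}\Bigl|\frac1H\sum_{0\le i<H}f(m+Qi)\Bigr|\ge\vep\frac{\varphi(Q)}QX,
\]
then $D_Q(f,\chi n^{it};X)\le C$ for some $\chi$ modulo $Q$ and some $|t|\le2X$.
\end{Th}

This is a special case of the hybrid theorem of Klurman, Mangerel and Ter\"av\"ainen \cite[Theorem~1.6]{KMT}. In our range their exceptional set of moduli is empty, and every $Q$ is typical in their sense. Their main term is bounded by Hal\'asz's inequality for the integers coprime to $Q$ \cite[Section~2]{BGS}.

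From now on, implied constants may depend on $\vep$ and $h$.

\begin{Prop}\label{p:average}
Let $\alpha_0,Q\le e^{T^7}$ be positive integers, let $(b,Q)=1$, and let $e^{-T^7}\le\vartheta\le1$. Put $X=x/\alpha_0$ and $I=(X,X+\vartheta X]$. If
\[
\sum_{p\in\cP}\frac1p\,\Bigl|\mathop{\E}_{m\in pI,\ m\equiv pb\,(Q)}f(m)g(\alpha_0m+ph)\Bigr|\ge\vep L,
\]
then $f$ is $(O(1),Q,x)$-pretentious.
\end{Prop}

\begin{proof}
We cover ranges of primes by \emph{cells}
\[
\{p\in(P,P+\vartheta'P]:\ p\equiv p_0\bmod R\},
\]
where $P$ runs through a geometric progression of ratio $1+\vartheta'$ and $p_0$ through the reduced classes. Put $J=\vartheta'P/R$ and $\tau=R/(\varphi(R)\log P)$. Let $r(u)$ count the pairs in the cell with $p-p'=Ru$. When $R/\vartheta'\le\sqrt P$, the upper bound sieve \cite{HaRi} gives $r(u)\ll\tau^2J|u|/\varphi(|u|)$ for $u\ne0$, and
\begin{equation}\label{eq:sieve}
|\text{cell}|\ll\tau J,\qquad\sum_ur(u)^2\ll\tau^4J^3.
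\end{equation}
These constants are absolute. The cells with a given $P$ have $\sum\tau J/P=\vartheta'/\log P$.

\smallskip
\emph{Step 1: a frequency for each large cell.} Cover $\cP$ by cells with $R=Q\alpha_0$ and $\vartheta'$ a small constant multiple of $\vep\vartheta$. To a cell attach the block
\[
\cB=\{m\in PI:\ m\equiv p_0b\bmod Q\}.
\]
Replacing the range of $m$ by $\cB$ changes each average by $O(\vartheta'/\vartheta)$. So there is a family of cells, which we call \emph{large}, with $\sum\tau J/P\gg L$, each of which satisfies
\[
\sum_{p\in\text{cell}}\Bigl|\sum_{m\in\cB}f(m)g(\alpha_0m+ph)\Bigr|\gg\tau J|\cB|.
\]
Fix a large cell, and put $f_\cB=f\one_\cB$ and $Q_1=Q|h|$. If $p=p_0+Rj$, then $\alpha_0m+ph=\alpha_0(m+Qhj)+p_0h$. Take $m+Qhj$ as a new variable and remove $g$ by the Cauchy--Schwarz inequality. This gives
\[
\sum_ur(u)|\hat\sigma(u)|\gg\tau^2J^2,\quad\text{where}\quad\hat\sigma(u):=\frac1{|\cB|}\sum_mf_\cB(m+Q_1u)\overline{f_\cB(m)}.
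\]
By \eqref{eq:sieve}, $\sum_{|u|\le J}|\hat\sigma(u)|^2\gg J$. The $\hat\sigma(u)$ are the Fourier coefficients of a positive measure $\sigma$ of mass at most $1$. With $H=\lceil2J\rceil$ and $e(t)=e^{2\pi it}$, we get
\[
\iint\Bigl|\frac1H\sum_{0\le j<H}e(j(\xi'-\xi))\Bigr|^2d\sigma(\xi')\,d\sigma(\xi)\gg1.
\]
Hence there is a $\xi$, depending on the cell, such that
\begin{equation}\label{eq:freq}
\sum_m\Bigl|\frac1H\sum_{0\le j<H}f_\cB(m+Q_1j)e(-j\xi)\Bigr|\gg|\cB|.
\end{equation}

\emph{Step 2: the frequency is nearly rational.} We carry out K\'atai's argument \cite{Ka} inside $\cB$. By \eqref{eq:freq}, we can partition $\Z$ into progressions of $H$ terms and difference $Q_1$, called \emph{pieces}, so that $|\sum f(m)\phi(m)|\gg|\cB|$. Here $\phi(m)$ is $\one_\cB(m)e(-\xi m/Q_1)$ times a unimodular constant on each piece. Only $O(|\cB|/H)$ pieces meet $\cB$.

The Tur\'an--Kubilius inequality on the progression $\cB$, for the primes $\ell$ in $(e^{T^{10}},e^{T^{11}}]$, gives
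\[
\Bigl|\sum_\ell\sum_nf(\ell)f(n)\phi(\ell n)\Bigr|\gg L|\cB|.
\]
Cover these primes by cells of modulus $Q_1$ and relative length $\vartheta$. One of these cells, with parameters $P',J',\tau'$, contributes $\gg\tau'J'|\cB|/P'$. For $\ell$ in this cell, $n$ is confined to a set of size $O(|\cB|/P')$. By the Cauchy--Schwarz inequality, $\gg(\tau'J')^2$ pairs $\ell,\ell'$ of the cell satisfy
\[
\Bigl|\sum_n\phi(\ell n)\overline{\phi(\ell'n)}\Bigr|\gg|\cB|/P'.
\]
Write $\ell-\ell'=Q_1u$. The last sum splits into $O(|\cB|/H)$ geometric sums of ratio $e(-\xi Q_1u)$. So the distance from $\xi Q_1u$ to $\Z$ is $O(P'/H)$. By \eqref{eq:sieve}, our pairs give $\gg J'$ distinct values $|u|\le J'$, and two of these differ by $O(1)$. Consequently there is a positive integer $s_1\ll1$, which we may take the same for all large cells, such that $s_1Q_1\xi$ is within $O(e^{-T^{99}})$ of $\Z$.

Put $H_1=\lfloor e^{T^{50}}\rfloor$, and let $s'$ be any fixed multiple of $s_1$. In \eqref{eq:freq}, replace $j$ by $j+s'Q_1i$ and average over $0\le i<H_1$. The phase changes by $o(1)$, and $s'Q_1H_1=o(H)$. With $s_0=s_1h^2$, we conclude that for every fixed multiple $s$ of $s_0$
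\begin{equation}\label{eq:short}
\sum_{m\in\cB}\Bigl|\frac1{H_1}\sum_{0\le i<H_1}f(m+sQ^2i)\Bigr|\gg|\cB|,
\end{equation}
with a constant independent of $s$.

\smallskip
\emph{Step 3: summing over the blocks.} Some dyadic range $P_1\le P\le2P_1$ contains $\gg\varphi(R)/\vartheta$ large cells. Put $X_1=P_1X=x^{1+o(1)}$. Their blocks lie in $(X_1,4X_1]$, have size $\asymp\vartheta X_1/Q$, and cover each integer $O(\varphi(R)/\varphi(Q))$ times. So the sum in \eqref{eq:short}, extended over all $m\in(X_1,4X_1]$ coprime to $Q$, is $\gg X_1\varphi(Q)/Q$.

Write $m=m_0m_1$, where $m_0$ divides a power of $s_0$ and $(m_1,s_0)=1$. For a large constant $C_2\in\N$, the terms with $m_0>C_2$ make up less than half of this lower bound. Take $s=s_0^{C_2}$. If $m_0\le C_2$, then $s_0m_0\mid s$, and so
\[
f(m+sQ^2i)=f(m_0)f(m_1+Q_2i),\qquad Q_2:=(s/m_0)Q^2,\qquad(m_1,Q_2)=1.
\]
For some $m_0\le C_2$ and some dyadic range of $m_1$, Theorem~\ref{t:KMT} therefore applies with modulus $Q_2$ and length $H_1$. This proves the proposition.
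\end{proof}

\subsection{End of the proof}
Let $A=\frac q{yZ}\sum_{n\in S}w(n,n+h)f(n)g(n+h)$. By assumption and \eqref{eq:meanw}, $|A|\ge\vep-o(1)$. The $n\in S$ with $p\mid n(n+h)$ contribute $O(e^{T^2}/p)$, so
\[
A_p^0=f(p)g(p)A+o(1).
\]

We claim that $\sum_{p\in\cP}|f(p)g(p)|^2/p\ge L/2$. If not, then
\[
\Xi(n):=\sum_{p\in\cP,\ p\mid n}(1-|f(p)|)+\sum_{p\in\cP,\ p\mid n+h}(1-|g(p)|)
\]
has Haar mean $\gg L$ and variance $O(L)$, and it is independent of $w$. Also $|f(n)g(n+h)|\le e^{-\Xi(n)}$, except in the negligible case where $p^2\mid n(n+h)$ for some $p\in\cP$. Lemma~\ref{l:simple}, applied to $w\cdot(\Xi-\E\Xi)^2$, would then give $A=o(1)$. This proves the claim.

Proposition~\ref{p:decouple} with $c_p=\overline{f(p)g(p)}$ now yields
\begin{equation}\label{eq:large}
\sum_{p\in\cP}|A_p|/p\ge\vep L/3.
\end{equation}

Let $\alpha,\beta$ run over the coprime squarefree products of primes of $\cH$ with $\omega_\cH(\alpha\beta)\le3zL$, and put
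\[
\varpi(\alpha,\beta)=\frac{(z-1)^{\omega_\cH(\alpha\beta)}}{\alpha\beta Z}\qquad(0^0=1).
\]
Then $\varpi$ has total mass at most $1$. The function $\sum_{\alpha\mid n,\ \beta\mid n^+}(z-1)^{\omega_\cH(\alpha\beta)}$ is at least $w(n,n^+)$, and both have mean $(1+o(1))Z$ on $S_p$. Therefore
\[
A_p=\sum_{\alpha,\beta}\varpi(\alpha,\beta)A_p(\alpha,\beta)+o(1),
\]
where $A_p(\alpha,\beta)$ is the mean of $f(n)g(n^+)$ over the $n\in S_p$ with $\alpha\mid n$ and $\beta\mid n^+$.

These $n$ are the numbers $\alpha_0m$, with $\alpha_0=(a,q)\alpha$ and $m$ as in Proposition~\ref{p:average}. Here $\vartheta=y/x$, $Q=\beta q/(a,q)$, and the reduced class $b$ does not depend on $p$. By our hypothesis on $f$, we have $f(n)=f(\alpha_0)f(m)$ for all but a proportion $o(1)$ of them. By \eqref{eq:large} and Proposition~\ref{p:average}, $f$ is $(O(1),q\beta,x)$-pretentious for a set of pairs $(\alpha,\beta)$ of $\varpi$-measure $\gg1$.

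It remains to remove $\beta$. The $\varpi\otimes\varpi$-measure of the event $(\beta,\beta')>1$ is at most $\sum_\cH z^2/\ell^2=o(1)$. So there are coprime $\beta,\beta'$, characters $\chi$ modulo $s(q\beta)^2$ and $\chi'$ modulo $s'(q\beta')^2$ with $s,s'\ll1$, and $|t|,|t'|\le x^2$, such that both $\chi n^{it}$ and $\chi'n^{it'}$ are at bounded $D_q$-distance from $f$. Put $x_0=\exp((\log x)^{3/4})$. The triangle inequality gives
\[
\re\sum_{x_0<p\le x}\frac{\chi\overline{\chi'}(p)p^{i(t-t')}}p\ge\frac14\log\log x-O(1).
\]
For a nonprincipal character of modulus at most $\exp(\sqrt{\log x})$, the left-hand side is bounded above, by the bound for sifted $L$-functions in \cite[Lemma~4.1]{Ko}. Hence $\chi$ and $\chi'$ are induced by the same primitive character. Its conductor divides both moduli, so it divides $ss'q^2$. Thus $f$ is $(O(1),q,x)$-pretentious. Theorem~\ref{t:weighted} and the Main Theorem are proved. \qed

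\section{Consequences and examples}\label{s:last}
\begin{proof}[Proof of Corollary~\ref{c:main}]
(a) Take $q=1$ and $G_1=G_2=\bs^1$. Only finitely many pairs $(k,\chi)$ occur in (ii). For each of them
\[
D_1(u^k,\chi n^{it};x)^2\ge D_1(u^k,\chi n^{it};x^2)^2-O(1),
\]
which tends to infinity uniformly in $|t|\le x^2$. So (i) holds.

(b) Take $y=x=\exp((\log q)^{1/c})$ and $u_1(n)=u_2(n)=e(\Omega(n)/m)$, with values in the group of $m$-th roots of unity. Let $\chi$ and $t$ be as in (ii). By \cite{OA3}, Dirichlet $L$-functions have no zeros in $\re s>7/8$. With $x_0$ as above, it follows that
\[
\sum_{x_0<p\le x}\frac{\chi(p)p^{it}}p=\one_{\chi\text{ principal}}\int_{\log x_0}^{\log x}\frac{e^{itv}}v\,dv+O(1).
\]
This is within $O(1)$ of a real number in $[0,\frac14\log\log x]$. Hence $D_q(\zeta^{\Omega},\chi n^{it};x)^2\gg_m\log\log x$ for every $m$-th root of unity $\zeta\ne1$, and (ii) is impossible.
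\end{proof}

\begin{Remark}
In Corollary~\ref{c:main}(a) we assumed strong aperiodicity, and (i) can fail if the powers are merely aperiodic. Indeed, for an MRT function $u$ there are arbitrarily large $x$ such that $u(n+1)/u(n)=1+o(1)$ for all but $o(x)$ integers in $(x,2x]$; see \cite[Section~3]{GLR}.
\end{Remark}

\begin{Remark}
Sparse sets have obstructions which long intervals do not. Let $u_j(n)=n^{it_j}$ with $t_1/x=t_2/(x+h)$. Then $u_1(n)/u_2(n+h)$ is nearly constant on $(x,x+y]$ as long as $t_1=o(x^3/y^2)$. So the usual range $|t|\le x$ would not suffice in (ii).

Similarly, let $q\nmid a(a+h)$ be a large prime. Let $\chi$ be a primitive character modulo $q^2$, redefined by $\chi(q)=1$. Then $\chi(n)^a/\chi(n+h)^{a+h}$ is constant on $n\equiv a\bmod q$. So the modulus $sq^2$ cannot be replaced by $sq$.
\end{Remark}

\begin{Remark}
For $z=1$ the weight equals $1$ outside a negligible part of $S$. Theorem~\ref{t:weighted} then concerns unweighted correlations, for $\eta\ge\exp(-\frac12c^2(\log\log x)^2)$. For smaller $\eta$, the term $\alpha_1=\alpha$ in \eqref{eq:Phi} is what forces us to take $z$ large.
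\end{Remark}

Two questions remain. Does the Main Theorem hold for $\eta\ge x^{-c}$, with $c$ depending on $\vep$? Does it hold for blocks of every length?

\begin{thebibliography}{99}
\bibitem{Aj} M. Ajtai, {\em Approximate counting with uniform constant-depth circuits}, in: Advances in Computational Complexity Theory, DIMACS Ser. 13, Amer. Math. Soc., 1993, 1--20.
\bibitem{AGM} N. Alon, O. Goldreich, Y. Mansour, {\em Almost $k$-wise independence versus $k$-wise independence}, Inform. Process. Lett. 88 (2003), 107--110.
\bibitem{BGS} A. Balog, A. Granville, K. Soundararajan, {\em Multiplicative functions in arithmetic progressions}, Ann. Math. Qu\'e. 37 (2013), 3--30.
\bibitem{BC} C. Bordenave, B. Collins, {\em Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019), 811--875.
\bibitem{Br} M. Braverman, {\em Polylogarithmic independence fools $AC^0$ circuits}, J. ACM 57 (2010), Art. 28.
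\bibitem{FLR} N. Frantzikinakis, M. Lema\'nczyk, T. de la Rue, {\em Furstenberg systems of pretentious and MRT multiplicative functions}, arXiv:2304.03121.
\bibitem{GLR} A. Gomilko, M. Lema\'nczyk, T. de la Rue, {\em On Furstenberg systems of aperiodic multiplicative functions of Matom\"aki, Radziwi\l\l\ and Tao}, arXiv:2006.09958.
\bibitem{HaRi} H. Halberstam, H.-E. Richert, {\em Sieve Methods}, Academic Press, 1974.
\bibitem{HR} H. A. Helfgott, M. Radziwi\l\l, {\em Expansion, divisibility and parity}, arXiv:2103.06853.
\bibitem{Ka} I. K\'atai, {\em A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986), 223--225.
\bibitem{KM1} O. Klurman, A. P. Mangerel, {\em Rigidity theorems for multiplicative functions}, Math. Ann. 372 (2018), 651--697.
\bibitem{KM2} O. Klurman, A. P. Mangerel, {\em On the orbits of multiplicative pairs}, Algebra Number Theory 14 (2020), 155--189.
\bibitem{KMT} O. Klurman, A. P. Mangerel, J. Ter\"av\"ainen, {\em Multiplicative functions in short arithmetic progressions}, Proc. Lond. Math. Soc. 127 (2023), 366--446; arXiv:1909.12280.
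\bibitem{Ko} D. Koukoulopoulos, {\em Pretentious multiplicative functions and the prime number theorem for arithmetic progressions}, Compos. Math. 149 (2013), 1129--1149.
\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l, T. Tao, {\em An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015), 2167--2196.
\bibitem{OA1} OpenAI, {\em Ordinary two-point correlations of multiplicative functions}, preprint, 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, {\em Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint, 2026, github.com/openai/math.
\bibitem{OA3} OpenAI, {\em The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026, github.com/openai/math.
\bibitem{Pi} C. Pilatte, {\em Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.
\bibitem{Tao} T. Tao, {\em The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.
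\bibitem{TT} T. Tao, J. Ter\"av\"ainen, {\em Quantitative correlations and some problems on prime factors of consecutive integers}, arXiv:2512.01739.
\bibitem{Tardy} N. Tardy, {\em Two-point correlations of multiplicative functions with dense orbits}, arXiv:2608.26814.
\end{thebibliography}
\end{document}
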